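\documentclass[twoside]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\e}{\varepsilon}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Decay to equilibrium for coagulation-fragmentation equations without detailed balance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper proves uniqueness and global stability of equilibria for two infinite-dimensional classes of coagulation-fragmentation equations, without assuming detailed balance. The mass and the size of the data are arbitrary, and there is no small parameter. The first class contains Smoluchowski's Brownian kernel with uniform binary breakup at rate $x^\gamma$, $1/3<\gamma\le1$. The second consists of all concave sum kernels with random scission. In both of these examples the convergence is exponential in polynomially weighted $L^1$ norms. For the discrete equations with random scission we obtain explicit rates that are uniform in the mass and in the kernel. The proofs replace the entropy by a Hilbert norm in which the nonlinear flow is a contraction, and by a Lyapunov functional based on the concave order.
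\end{abstract}

\noindent{\bf Keywords:} Coagulation-fragmentation equations, Brownian kernel, absence of detailed balance, contraction estimates, convergence rates.

\noindent{\bf AMS Mathematics Subject Classification:} Primary: 45K05, 34D23. Secondary: 47B44, 82C05.

\section{Introduction}

We are concerned with the coagulation-fragmentation equation, which in weak form reads
\begin{equation}\label{CF}
\frac{d}{dt}\pair{\psi}{f_t}=\frac12\iint K(x,y)\,\Delta\psi(x,y)\,f_t(dx)f_t(dy)+\pair{A\psi}{f_t}.
\end{equation}
Here $\pair{\psi}{f}=\int\psi\,df$ and $\Delta\psi(x,y)=\psi(x+y)-\psi(x)-\psi(y)$. The measure $f_t$ is the distribution of cluster sizes, clusters of sizes $x$ and $y$ merge at rate $K(x,y)$, and $A$ describes breakup at a uniformly chosen point. In the \emph{continuous case} sizes lie in $(0,\infty)$, a cluster breaks at rate $a(x)=x^\gamma$, and
\begin{equation}\label{Acont}
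A\psi(x)=x^{\gamma-1}\int_0^x\bigl(\psi(y)+\psi(x-y)-\psi(x)\bigr)\,dy .
\end{equation}
In the \emph{discrete case} sizes lie in $\N=\{1,2,\dots\}$ and every bond of a chain breaks at unit rate. We then put $\gamma=1$, $a(i)=i-1$ and
\begin{equation}\label{Adisc}
A\psi(i)=\sum_{j=1}^{i-1}\bigl(\psi(j)+\psi(i-j)-\psi(i)\bigr).
\end{equation}
Breakup with $\gamma=1$ is known as random scission. In either case the mass $\varrho=\pair{x}{f_t}$ is conserved. The basic example of a kernel is Smoluchowski's kernel for Brownian spheres,
\begin{equation}\label{Brownian}
K(x,y)=(x^{1/3}+y^{1/3})(x^{-1/3}+y^{-1/3}).
\end{equation}

One expects merging and breakup to come into balance, so that $f_t$ tends to an equilibrium determined by $\varrho$. Nearly all proofs of such statements use \emph{detailed balance}, which supplies an entropy. Aizenman and Bak \cite{AB} obtained exponential convergence for constant coefficients in this way, and convergence for more general coefficients was proved in \cite{CdC,LM,Canizo}. The Becker-D\"oring equations \cite{BCP} always satisfy detailed balance, and for them rates are known \cite{JN,CL,CEL}. In particular Murray and Pego \cite{MP} proved polynomial decay of small perturbations with polynomial moments, viewing these equations as a model for general systems with detailed balance.

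Detailed balance is, however, a rigid algebraic constraint. For \eqref{CF} it asks for a positive function with $K(x,y)Q(x)Q(y)=2(x+y)^{\gamma-1}Q(x+y)$. Computing $Q(4)/Q(1)^4$ in two ways then gives
\[
2^{1-\gamma}K(1,1)K(2,2)=3^{1-\gamma}K(1,2)K(1,3),
\]
which is false for \eqref{Brownian} whenever $\gamma\le1$.

Much less is known without detailed balance. Equilibria for power-law coefficients were constructed by compactness in \cite{EMR,Laurencot}, a method that gives neither uniqueness nor stability. Some explicit models have been analyzed: affine kernels with random scission by Dubovski\u\i\ and Stewart \cite{DS}, constant rates by Degond, Liu and Pego \cite{DLP}, and steady states for constant $K$ by Krapivsky \cite{Krapivsky}. Fournier and Mischler \cite{FM} proved exponential convergence for discrete systems of small mass. Recently Bhattacharya and Throm \cite{BT} treated arbitrary mass for bounded perturbations of the Aizenman-Bak coefficients, which must be small in terms of bounds on the data. Convergence cannot be taken for granted, as Pego and Vel\'azquez \cite{PV} found sustained oscillations in a Becker-D\"oring model with atomization.

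Our purpose is to prove global convergence for classes of coefficients that are neither solvable nor perturbative. The first class is defined by a positivity condition in the complex plane.

\begin{definition}\label{Def:Class}
Let $\kappa>0$. A positive symmetric kernel belongs to $\mathcal K_\kappa$ if for each $y>0$ the function $z\mapsto K(z^{1/\kappa},y)$ extends holomorphically to $\{\re z>0\}$ with non-negative real part. It is \emph{coercive} if this real part is at least $K_0(y)$ for a continuous positive function $K_0$.
\end{definition}

For $\kappa=1/3$ the variable $z$ is the radius of the cluster. The Brownian kernel equals $2+zy^{-1/3}+z^{-1}y^{1/3}$, so it is a coercive element of $\mathcal K_{1/3}$. The kernel
\begin{equation}\label{Power}
K(x,y)=x^\alpha y^\beta+x^\beta y^\alpha
\end{equation}
lies in $\mathcal K_\kappa$ if $|\alpha|,|\beta|\le\kappa$, and is coercive if $-\kappa<\alpha\le0\le\beta<\kappa$. No homogeneity is required: $\mathcal K_\kappa$ is closed under sums, positive multiples, reciprocals and geometric means. We assume one of the following.
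\begin{enumerate}
\item[(H1)] $K\in\mathcal K_\kappa$, where $0<\kappa\le1/3$ and $\kappa<\gamma\le1$.
\item[(H2)] $K(x,y)=g(x)+g(y)$ with $g$ positive and concave on $(0,\infty)$, and $\gamma=1$.
\end{enumerate}
Assumption (H2) includes $x^\alpha+y^\alpha$ for all $0\le\alpha\le1$.

For $k\ge2$ let $X_k$ be the Banach space of signed measures with
\[
\|h\|_{X_k}:=\pair{W_k}{|h|}<\infty,\qquad W_k(x):=x^{-1/2}+x^k .
\]
In the discrete case this is the space $\ell^1(i^k)$. Solutions and equilibria are taken in $X_2$ (see Definition \ref{Def:Solution}). Our main results are the following.

\begin{theorem}\label{Thm:Main}
In the continuous case assume {\rm(H1)} or {\rm(H2)}, and let $\varrho>0$. Then \eqref{CF} has exactly one equilibrium $Q$ of mass $\varrho$. Every non-negative $f_0\in X_2$ of mass $\varrho$ generates a unique solution, and
\begin{equation}\label{StrongConv}
\lim_{t\to\infty}\pair{1+x^k}{|f_t-Q|}=0\qquad\text{for all }k\ge0.
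\end{equation}
If $K$ is coercive or {\rm(H2)} holds, there is $\lambda>0$, depending only on $K$, $\gamma$ and $\varrho$, such that
\begin{equation}\label{ExpConv}
\|f_t-Q\|_{X_k}\le C(k,f_0)\,e^{-\lambda t}\qquad\text{for all }k\ge2,\ t\ge1 .
\end{equation}
\end{theorem}

\begin{theorem}\label{Thm:Discrete}
In the discrete case all conclusions of Theorem \ref{Thm:Main} hold, and coercivity is not needed. For every mass, \eqref{ExpConv} holds with $\lambda=1/2$ under {\rm(H1)} and with $\lambda=1$ under {\rm(H2)}.
\end{theorem}

Remark \ref{Rem:Sharp} shows that \eqref{ExpConv} can fail in the continuous case without coercivity, and that $\lambda=1$ is the best constant valid for all kernels in (H2). We make no claim about coefficients outside (H1) and (H2), such as $\gamma>1$ or product kernels $(xy)^\alpha$ with $\alpha>1/3$.

Under (H1) the mechanism is a contraction property of the full nonlinear flow. Put
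\begin{equation}\label{Def:H}
e_q(x):=1-e^{-qx},\qquad \hat h(q):=\pair{e_q}{h},\qquad
\|h\|_H^2:=\int_0^\infty \hat h(q)^2\,\frac{dq}{q^{1+p}},\qquad p:=2-\kappa .
\end{equation}
Since $|\hat h(q)|\le(q\wedge1)\|h\|_{X_2}$ and $\hat h$ determines $h$, this defines a Hilbert norm on $X_2$.

\begin{theorem}\label{Thm:Contraction}
Assume {\rm(H1)}, and let $f,\tilde f$ be solutions of equal mass. Then $\|f_t-\tilde f_t\|_H$ is non-increasing, and
\begin{equation}\label{PolyDecay}
\|f_t-\tilde f_t\|_H\le C(1+t)^{-p/(2\gamma)} .
\end{equation}
In the discrete case $\|f_t-\tilde f_t\|_H\le e^{-t/2}\|f_0-\tilde f_0\|_H$. If $K$ is coercive and $\tilde f\equiv Q$ is an equilibrium, then $\|f_t-Q\|_H\le e^{-\lambda_0t}\|f_0-Q\|_H$ with $\lambda_0>0$ independent of $f$.
\end{theorem}

To prove this we show that coagulation and fragmentation are separately dissipative in $H$. For coagulation, Pick's theorem reduces the whole class $\mathcal K_\kappa$ to the single function $x^\kappa$, and the resulting quadratic form is bounded below by a sum of squares. Under (H2) we use instead a Lyapunov functional that resembles Hilbert's projective metric.

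The transform $\hat h$ is familiar from the work of Menon and Pego \cite{MenonPego}. Contraction in weighted supremum norms of Laplace transforms was shown for pure coagulation with solvable kernels by Ca\~nizo, Lods and Throm \cite{CLT}. Such norms were combined with analyticity of $K$, for nearly constant kernels, by Niethammer, Throm and Vel\'azquez \cite{NTV}. To pass from $H$ to $X_k$ we split the linearized operator into a dissipative and a regularizing part, an idea taken from \cite{GMM,CL,MP}.

\subsection{Assumptions and Preliminaries}

Throughout, (H1) or (H2) is in force. Under (H2) we set $\kappa=1/3$, so that $H$ is defined. The letters $c,C$ denote positive constants that may change between occurrences. We write
\[
M_k(f)=\pair{x^k}{f},\qquad \Lambda_f(x)=\int K(x,y)f(dy),\qquad [x]=\max(x,1/x).
\]
We use the elementary half of Pick's theorem \cite[Ch.~I]{Garnett}.

\begin{proposition}\label{Prop:Pick}
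If $F$ is holomorphic with $\re F\ge0$ on $\{\re z>0\}$ and real on $(0,\infty)$, then $(F(z)+F(z'))/(z+z')$ is a positive semidefinite kernel on $(0,\infty)$.
\end{proposition}

The $2\times2$ minors give $K(x,y)\le[x/x']^\kappa K(x',y)$ for $K\in\mathcal K_\kappa$. Let $\Omega(y)=\max(y^{-\kappa},y)$. Let $\omega(y)=[y]^{-\kappa}$ under (H1) and $\omega(y)=y\wedge1$ under (H2). In both cases $K$ is continuous, and
\begin{equation}\label{Kbounds}
\omega(y)K(x,1)\le K(x,y)\le\Omega(y)K(x,1),\qquad c[x]^{-\kappa}\le K(x,1)\le C\Omega(x).
\end{equation}
Note that $a\le\Omega$, and that $\Omega=o(W_2)$ at $0$ and at $\infty$.

\begin{definition}\label{Def:Solution}
A solution is a weakly continuous family $(f_t)_{t\ge0}$ of non-negative measures, bounded in $X_2$ on bounded time intervals, which satisfies the time-integrated form of \eqref{CF} for all bounded measurable $\psi$. An equilibrium is a solution that is constant in time.
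\end{definition}

A solution is locally Lipschitz in total variation. It is therefore continuous in the norm with weight $\Omega$, and hence $C^1$ in total variation. Taking $\psi=x\wedge n$ and using dominated convergence shows that mass is conserved. We always suppose that $\varrho>0$.

We will also need a form of Kato's inequality.

\begin{lemma}\label{Lem:Kato}
Suppose $\partial_th_t=S_t-r_th_t$, where $S_t$ and $r_th_t$ are continuous in total variation and $r_t(x)\ge0$ is continuous in $(t,x)$. Then for $W\ge0$ and $s<t$,
\[
\pair{W}{h_t^\pm}+\int_s^t\pair{Wr_\tau}{h_\tau^\pm}\,d\tau\le\pair{W}{h_s^\pm}+\int_s^t\pair{W}{S_\tau^\pm}\,d\tau .
\]
\end{lemma}

\begin{proof}
By Duhamel's formula, $h_t^\pm\le e^{-\int_s^tr}h_s^\pm+\int_s^te^{-\int_\tau^tr}S_\tau^\pm\,d\tau$. The measure on the right satisfies the asserted relation with equality.
\end{proof}

\section{Dissipation Estimates in $H$}\label{Sec:Dissipation}

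In this section we assume (H1). Since $\Delta e_q(x,y)=-e_q(x)e_q(y)$, the effect of coagulation on the norm of $H$ is governed by the kernels
\[
N_y(x,x'):=\int_0^\infty e_q(x)e_q(x')e_q(y)\,\frac{dq}{q^{1+p}},\qquad y>0 .
\]
These are clearly positive semidefinite, which settles the case of constant $K$. The key estimate of the paper is the following stronger statement.

\begin{proposition}\label{Prop:Key}
For every $y>0$ the kernel $(x^\kappa+x'^\kappa)N_y(x,x')$ is positive semidefinite.
\end{proposition}

\begin{proof}
Let $\phi(q)=\sum_jc_je_q(x_j)$ be a finite real combination, and put $D\phi(q)=\sum_jc_jx_j^\kappa e_q(x_j)$. We must show that
\[
I:=\int_0^\infty e_q(y)\,\phi(q)\,D\phi(q)\,q^{\kappa-3}\,dq\ge0 .
\]

1. We have $x^\kappa=c_\kappa\int_0^\infty e_r(x)r^{-1-\kappa}dr$ with $c_\kappa=\kappa/\Gamma(1-\kappa)$, and $e_qe_r=e_q+e_r-e_{q+r}$. Hence
\[
D\phi(q)=c_\kappa\int_0^\infty\bigl(\phi(q)+\phi(r)-\phi(q+r)\bigr)\frac{dr}{r^{1+\kappa}} .
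\]
The integrand is unchanged if $\phi(r)$ is replaced by $\phi(r)-r\phi(q)/q$. Write $q=e^\tau$ and $v(\tau)=\phi(q)/q$. Translating the last term and scaling by $q$, we obtain
\begin{align*}
\frac{q^{\kappa-1}}{c_\kappa}D\phi(q)={}&\int_0^1s^{-\kappa}\bigl(v(\tau+\log s)-v(\tau)\bigr)\,ds\\
&+\int_1^\infty s\bigl((s-1)^{-1-\kappa}-s^{-1-\kappa}\bigr)\bigl(v(\tau)-v(\tau+\log s)\bigr)\,ds .
\end{align*}
(If the integral is cut off at $r=n$, the translation produces an error $O(n^{-\kappa})$.) By convexity, the weight in the last integral equals $(1+\kappa)s^{-1-\kappa}+j(s)$ with $j\ge0$.

Set $E(\tau)=e_q(y)=1-\exp(-ye^\tau)$, so that $I=\int_\R E\,v\,q^{\kappa-1}D\phi\,d\tau$. With primes denoting $\tau$-derivatives,
\begin{equation}\label{Eprops}
0\le E'\le E,\qquad E''\le E' .
\end{equation}
The functions $v,v'$ are bounded, $v=O(e^{-\tau})$ at $+\infty$, and $E=O(e^\tau)$ at $-\infty$. This justifies the uses of Fubini's theorem below.

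2. The contribution of $j$ to $I$ is non-negative. Indeed, for $\sigma>0$,
\[
\int_\R E(\tau)v(\tau)\bigl(v(\tau)-v(\tau+\sigma)\bigr)d\tau\ge\frac12\int_\R\bigl(E(\tau)-E(\tau-\sigma)\bigr)v(\tau)^2\,d\tau\ge0 .
\]
Define
\[
V(\tau)=\int_0^\infty e^{-(1-\kappa)\sigma}v(\tau-\sigma)\,d\sigma,\qquad
U(\tau)=\int_0^\infty e^{-\kappa\sigma}v(\tau+\sigma)\,d\sigma ,
\]
so that $V'=v-(1-\kappa)V$ and $U'=\kappa U-v$. It remains to prove $\int_\R Ev\,D_0v\,d\tau\ge0$, where
\[
D_0v:=V-\frac{v}{1-\kappa}+(1+\kappa)\Bigl(\frac v\kappa-U\Bigr)=-\frac{V'}{1-\kappa}-\frac{1+\kappa}{\kappa}\,U' .
\]

3. Let $u=U+V$. Then $U=(1-\kappa)u+u'$ and $V=\kappa u-u'$. With
\[
b=1-2\kappa,\qquad \mu=\kappa(1-\kappa)=\frac{1-b^2}4,\qquad \eta=1+\frac{\kappa^2(1+\kappa)}{1-\kappa-\kappa^2},
\]
it follows that
\[
v=-(u''+bu'-\mu u),\qquad D_0v=-\frac{1-\kappa-\kappa^2}{\mu}\,(u''+\eta u').
\]
The functions $u,u',u''$ are bounded and decay exponentially at $+\infty$. We may therefore integrate by parts without boundary terms, and find
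\begin{multline*}
\int_\R E\,(u''+bu'-\mu u)(u''+\eta u')\,d\tau
=\int_\R E\Bigl(u''+\frac{u'}2\Bigr)^2d\tau+\frac\mu2\int_\R(\eta E'-E'')\,u^2\,d\tau\\
+\int_\R\Bigl(\Bigl(\eta b-\frac{b^2}4\Bigr)E-\frac{\eta+b-1}2\,E'\Bigr)u'^2\,d\tau .
\end{multline*}
The second term on the right is non-negative by \eqref{Eprops}, since $\eta\ge1$. Because $\kappa\le1/3$ we have $1/3\le b<1$ and $\eta-1\le4/15$. By \eqref{Eprops}, the coefficient of $u'^2$ is thus at least
\[
\Bigl(\frac b2-\frac{b^2}4-(\eta-1)\Bigl(\frac12-b\Bigr)\Bigr)E\ge\Bigl(\frac5{36}-\frac2{45}\Bigr)E\ge0 . \qedhere
\]
\end{proof}

In the next statement we put $K_0=0$ if $K$ is not coercive.

\begin{corollary}\label{Cor:Coag}
For all $h\in X_2$ and $y>0$,
\[
\iint K(x,y)N_y(x,x')\,h(dx)h(dx')\ge K_0(y)\int_0^\infty e_q(y)\,\hat h(q)^2\,\frac{dq}{q^{1+p}} .
\]
\end{corollary}

\begin{proof}
Let $F(x)=K(x,y)-K_0(y)$, and write
\[
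\bigl(F(x)+F(x')\bigr)N_y(x,x')=\frac{F(x)+F(x')}{x^\kappa+x'^\kappa}\cdot(x^\kappa+x'^\kappa)N_y(x,x').
\]
The two factors are positive semidefinite by Propositions \ref{Prop:Pick} and \ref{Prop:Key}, and so is their product by Schur's theorem. The product is continuous, and it is bounded by $C_yW_2(x)W_2(x')$ because $N_y\le C(xx')^{p/2}$. Restricting $h$ to compact sets and approximating by finite sums of atoms, we see that its integral against $h\otimes h$ is non-negative.
\end{proof}

We turn to fragmentation, for which the mass constraint is essential. Define
\[
\mathcal A(h):=\int_0^\infty\hat h(q)\,\pair{Ae_q}{h}\,\frac{dq}{q^{1+p}} .
\]

\begin{proposition}\label{Prop:Frag}
Let $h\in X_2$ and $M_1(h)=0$. In the continuous case there is $c_0=c_0(\kappa,\gamma)>0$ such that
\begin{equation}\label{FragDiss}
\mathcal A(h)\le-c_0\int_0^\infty\hat h(q)^2\,\frac{dq}{q^{1+p+\gamma}} .
\end{equation}
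In the discrete case $\mathcal A(h)\le-\frac12\|h\|_H^2$.
\end{proposition}

\begin{proof}
1. Consider the continuous case. For $0<\re z<1$ we have $\int_0^\infty e_q(x)q^{-1-z}dq=-\Gamma(-z)x^z$. Parseval's formula gives
\[
\int_0^\infty e_q(x)e_q(x')\frac{dq}{q^{1+p}}=\frac1{2\pi i}\int_{\re z=p/2}\Gamma(-z)\Gamma(z-p)\,x^zx'^{\,p-z}\,dz .
\]
Since $Ax^z=\frac{1-z}{1+z}x^{z+\gamma}$, it follows that
\[
\mathcal A(h)=\frac1{2\pi i}\int_{\re z=p/2}\frac{1-z}{1+z}\,\Gamma(-z)\Gamma(z-p)\,M_{z+\gamma}(h)M_{p-z}(h)\,dz .
\]
The function $\zeta\mapsto M_\zeta(h)$ is bounded and holomorphic for $0<\re\zeta<2$, and the Gamma factors decay exponentially in $|\im z|$. We move the contour to $\re z=(p-\gamma)/2$. The only pole of the Gamma factors in between is at $z=p-1$, and it is cancelled because $M_1(h)=0$. On the new line $p-z=\overline{z+\gamma}$, so
\begin{gather*}
\mathcal A(h)=-\frac1{2\pi}\int_{\re z=(p-\gamma)/2}\re\Sigma(z)\,\bigl|\Gamma(-z-\gamma)M_{z+\gamma}(h)\bigr|^2\,|dz|,\\
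\Sigma(z):=\frac{z-1}{z+1}\,\frac{\Gamma(-z)}{\Gamma(-z-\gamma)}=\frac{(z+\gamma-1)(z+\gamma)}{z(z+1)}\cdot\frac{\Gamma(2-z)}{\Gamma(2-z-\gamma)} .
\end{gather*}
As $\hat h(q)=O(q^2)$, the identity $\int_0^\infty\hat h(q)q^{-1-\zeta}dq=-\Gamma(-\zeta)M_\zeta(h)$ extends to $0<\re\zeta<2$. By Plancherel's theorem, \eqref{FragDiss} will follow once $\re\Sigma\ge c_0$ on the line of integration.

2. If $\gamma=1$, then $\Sigma=1-z$ has real part $(3-p)/2$. Let $\gamma<1$ and, by symmetry, $\im z\ge0$. We have $\re(z+\gamma-1)=(\gamma-\kappa)/2>0$. The rational factor in $\Sigma$ has argument
\[
\bigl(\arg(z+\gamma-1)-\arg z\bigr)+\bigl(\arg(z+\gamma)-\arg(z+1)\bigr),
\]
which lies between $0$ and $\arg(z+\gamma-1)<\pi/2$. Next, $w=2-z-\gamma$ satisfies $\re w>0\ge\im w$. The formula
\[
\frac{\Gamma(w+\gamma)}{\Gamma(w)}=\frac{\gamma}{\Gamma(1-\gamma)}\int_0^1(1-s^w)\,s^{\gamma-1}(1-s)^{-1-\gamma}\,ds
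\]
shows that this quotient has positive real part. Its argument is
\[
\int_0^\gamma\im\frac{\Gamma'}{\Gamma}(w+s)\,ds=\int_0^\gamma\sum_{n\ge0}\frac{\im w}{|w+s+n|^2}\,ds\le0,
\]
and so lies in $(-\pi/2,0]$. Hence $\re\Sigma>0$ along the whole line. By Stirling's formula $\Sigma(z)\sim(-z)^\gamma$, so $\re\Sigma\to\infty$ at both ends. This proves \eqref{FragDiss}.

3. In the discrete case, summing a geometric series gives
\[
Ae_q(i)=i+\partial_qe_q(i)-\coth(q/2)\,e_q(i).
\]
Thus $\pair{Ae_q}{h}=\hat h'-\coth(q/2)\hat h$, and integration by parts yields
\[
\mathcal A(h)=-\int_0^\infty\Bigl(\coth\frac q2-\frac{1+p}{2q}\Bigr)\hat h(q)^2\frac{dq}{q^{1+p}} .
\]
Let $s=q/2$. From $\sinh s\le se^{s^2/6}$ we get $\coth^2s\ge s^{-2}+2/3$. By the Cauchy-Schwarz inequality, $\coth s\ge\frac3{4s}+\sqrt{7/24}$. Since $p\le2$ and $7/24>1/4$, the claim follows.
\end{proof}

\section{Decay Estimates}\label{Sec:Decay}

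In this section we prove Theorems \ref{Thm:Main}--\ref{Thm:Contraction}. We first obtain decay in $H$, under (H1) and then under (H2), and afterwards transfer it to $X_k$. We need the following a priori information. Its proof is independent of this section and is given in Section \ref{Sec:Bounds}.

\begin{theorem}\label{Thm:Bounds}
Every non-negative $f_0\in X_2$ is the initial value of a solution. Every solution satisfies, for all $k\ge2$ and $T>1$,
\begin{equation}\label{Bounds}
\sup_{t\ge0}\|f_t\|_{X_2}+\sup_{t\ge1}\|f_t\|_{X_k}+\int_1^T\pair{W_k\,(a+K(\cdot,1))}{f_t}\,dt<\infty .
\end{equation}
Under {\rm(H2)} solutions are unique, and there is an equilibrium of each mass.
\end{theorem}

\subsection{Contraction in $H$}

\begin{proof}[Proof of Theorem \ref{Thm:Contraction}]
Let $h=f-\tilde f$ and $\bar f=(f+\tilde f)/2$. Taking $\psi=e_q$ in \eqref{CF} gives
\[
\partial_t\hat h(q)=-\iint K(x,y)e_q(x)e_q(y)\,h(dx)\bar f(dy)+\pair{Ae_q}{h}.
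\]
Both terms, like $\hat h$, are $O(q\wedge1)$, even with $|h|$ in place of $h$. We may thus multiply by $\hat h(q)q^{-1-p}$ and integrate. By Corollary \ref{Cor:Coag},
\begin{equation}\label{Energy}
\frac12\frac d{dt}\|h\|_H^2\le\mathcal A(h)-\int_0^\infty\pair{K_0e_q}{\bar f}\,\hat h(q)^2\frac{dq}{q^{1+p}} .
\end{equation}
Proposition \ref{Prop:Frag} now gives the monotonicity, and all the claims in the discrete case.

In the continuous case let $\mathcal D$ be the integral in \eqref{FragDiss}. By \eqref{Bounds} we have $|\hat h|\le C$, so for every $R>0$
\[
\|h\|_H^2\le R^\gamma\mathcal D+CR^{-p}.
\]
Choosing $R$ so that the last term equals $\frac12\|h\|_H^2$, we find $\mathcal D\ge c\|h\|_H^{2+2\gamma/p}$. With \eqref{Energy} this implies \eqref{PolyDecay}. The constant depends on the solutions only through their bounds in $X_2$.

Finally, if $\tilde f\equiv Q$ then $\bar f\ge Q/2$, and \eqref{Energy} gives exponential decay at the rate
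\[
\lambda_0=\inf_{q>0}\Bigl(c_0q^{-\gamma}+\tfrac12\pair{K_0e_q}{Q}\Bigr).
\]
For coercive $K$ the second term is positive and increasing in $q$, so $\lambda_0>0$.
\end{proof}

\begin{corollary}\label{Cor:Equilibrium}
Under {\rm(H1)} solutions are unique, and there is exactly one equilibrium of each mass.
\end{corollary}

\begin{proof}
Both uniqueness statements follow from Theorem \ref{Thm:Contraction}. Let $f$ be a solution of mass $\varrho$. Applying \eqref{PolyDecay} with $\tilde f_t=f_{t+s}$ shows that $\|f_t-f_{t+s}\|_H\to0$ as $t\to\infty$, uniformly in $s\ge0$. By \eqref{Bounds} the orbit is weakly precompact, and by Fatou's lemma any two limit points are at distance zero in $H$. Thus $f_t$ converges weakly to some $Q\in X_2$. Since $\Omega=o(W_2)$, the mass and the right side of \eqref{CF} pass to the limit for bounded continuous $\psi$. The limit of the right side must vanish, so $Q$ is an equilibrium.
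\end{proof}

\subsection{A Lyapunov functional for sum kernels}

Assume (H2), and let $f$ be a solution and $Q$ an equilibrium of the same mass $\varrho$. For $s>0$ put
\[
m(s,t)=\pair{x\wedge s}{f_t},\qquad m_*(s)=\pair{x\wedge s}{Q},\qquad R(s,t)=\frac{m(s,t)}{m_*(s)} .
\]
The ratio $R$ extends to a positive continuous function of $s\in[0,\infty]$, with $R(0,t)=M_0(f_t)/M_0(Q)$ and $R(\infty,t)=1$. Let $R_-(t)\le1\le R_+(t)$ be its minimum and maximum, and define
\[
\Psi(t):=R_+(t)-1-\log R_-(t).
\]
Every non-negative concave $\psi$ on $(0,\infty)$ is a superposition of $1$, $x$ and the functions $x\wedge s$ with non-negative coefficients. For such $\psi$ we therefore have
\begin{equation}\label{Concave}
R_-\pair{\psi}{Q}\le\pair{\psi}{f_t}\le R_+\pair{\psi}{Q}.
\end{equation}
Taking $\psi=e_q$ shows that $\|f_t-Q\|_H\le\Psi(t)\|Q\|_H$.

\begin{proposition}\label{Prop:Sum}
The function $\Psi$ is non-increasing, and $\Psi(t)\le Ce^{-\lambda_0t}$ with $\lambda_0>0$ independent of $f$. In the discrete case $\Psi(t)\le e^{-t}\Psi(0)$. In particular, $Q$ is the only equilibrium of mass $\varrho$.
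\end{proposition}

\begin{proof}
1. In the discrete case $m$ and $m_*$ are affine between consecutive integers, so the extrema of $R$ are attained on $\N\cup\{\infty\}$, and we consider only such $s$. In both cases $A(x\wedge s)=s(x-s)_+$. Also $\Delta(\cdot\wedge s)(x,y)=y\wedge(s-x)_+-y\wedge s$. Hence
\[
\partial_tm=s(\varrho-m)-Gm+Pm,\qquad G:=\pair{g}{f_t},\quad P(s):=\frac1{m(s)}\int_{x<s}g(x)\,m(s-x)\,f_t(dx).
\]
Let $G_*$ and $P_*$ be the same quantities for $Q$, and put $d(s)=s\varrho/m_*(s)-G_*$. Using the stationary equation for $m_*$, we obtain
\begin{equation}\label{Req}
\partial_tR=G_*-GR+(1-R)\,d+R\,(P-P_*).
\end{equation}
Taking $\psi=1$ in \eqref{CF} shows that $\varrho/M_0(Q)$ equals $G_*$ in the continuous case and $G_*+1$ in the discrete case. Since $m_*(s)\le sM_0(Q)$, we have $d\ge0$ and $d\ge1$ respectively. In the continuous case the same test function shows that \eqref{Req} holds at $s=0$, with $d=P=P_*=0$. We also note that
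\begin{equation}\label{Pbounds}
P\le G,\qquad P_*(s)\le\int_{x<s}g\,dQ\le G_* .
\end{equation}

2. We claim that $P\le R_+P_*$ at a finite maximum point $s$ of $R$, and $P\ge R_-P_*$ at a finite minimum point. We may assume $s>0$. Let $\chi(x)=g(x)m_*(s-x)\one_{x<s}$. On $(0,s)$ this is the product of two non-negative concave functions, one non-decreasing and one non-increasing, so it is concave there. It vanishes at $s$, with left derivative $-L$, where $L=g(s)M_0(Q)$. Thus $\chi+L(x\wedge s)$ is non-negative and concave on $(0,\infty)$.

Apply \eqref{Concave} to this function. At a maximum point $m(s)=R_+m_*(s)$, so the terms containing $L$ cancel and $\pair{\chi}{f_t}\le R_+\pair{\chi}{Q}$. Therefore
\[
P\,m(s)\le R_+\pair{\chi}{f_t}\le R_+^2P_*\,m_*(s)=R_+P_*\,m(s).
\]
At a minimum point the same argument applies with the inequalities reversed.

3. By \eqref{CF} and \eqref{Bounds} we have $|\partial_tm|\le C(s\wedge1)$, while $m_*\ge c(s\wedge1)$. So $R$ is Lipschitz in $t$, uniformly in $s$. For almost every $t$ it follows that $R_\pm'=\partial_tR(s_\pm,t)$, where $s_\pm$ is any point at which $R=R_\pm$. If $s_\pm$ is finite, step 2 gives
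\[
R(P-P_*)\le(R-1)P\quad\text{at }s_+,\qquad R(P-P_*)\ge-(1-R)P_*\quad\text{at }s_- .
\]
Inserting this in \eqref{Req}, we find
\begin{align}
R_+'&\le G_*-G-(R_+-1)\,(d+G-P)(s_+),\label{Rplus}\\
(-\log R_-)'&\le G-G_*-\frac{1-R_-}{R_-}\,(d+G_*-P_*)(s_-).\label{Rminus}
\end{align}
If $s_+=\infty$, then $R_+=1$ and $R_+'=0$, and $G\le G_*$ by \eqref{Concave}. So \eqref{Rplus} still holds, with its last term equal to zero. The case $s_-=\infty$ is similar.

4. The terms $G-G_*$ cancel when \eqref{Rplus} and \eqref{Rminus} are added. By \eqref{Pbounds}, $\Psi$ is non-increasing. Since $(1-R_-)/R_-\ge-\log R_-$, in the discrete case $\Psi'\le-\Psi$.

In the continuous case $Q$ charges every interval $(0,s)$, as otherwise the right side of \eqref{CF} would be positive for $\psi=\one_{(0,s)}$. Thus $d(s)>0$ for $s>0$, and $d$ is non-decreasing because $m_*$ is concave. Suppose $\Psi\le\Psi_0$. By \eqref{Concave} and step 2,
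\[
(G-P)(s_+)\ge e^{-\Psi_0}G_*-(1+\Psi_0)P_*(s_+).
\]
By \eqref{Pbounds} there is $s_0=s_0(\Psi_0)>0$ such that the last factors in \eqref{Rplus} and \eqref{Rminus} are at least $\frac12e^{-\Psi_0}G_*$ when $s_\pm\le s_0$. Otherwise they are at least $d(s_0)$. Hence $\Psi'\le-c(\Psi_0)\Psi$. In particular $\Psi\le1$ after a finite time, and we may take $\lambda_0=c(1)$.
\end{proof}

\subsection{Decay in $X_k$}

Under either hypothesis we now have a unique equilibrium $Q$ of mass $\varrho$, and $h_t=f_t-Q$ tends to zero in $H$. Define measures $\mathcal C^+(h)$ and $b_x$ by
\begin{align*}
\pair{\psi}{\mathcal C^+(h)}&=\frac12\iint K(x,y)\,\psi(x+y)\,h(dx)h(dy),\\
\pair{\psi}{b_x}&=\int K(x,y)\bigl(\psi(x+y)-\psi(y)\bigr)Q(dy)+A\psi(x)+a(x)\psi(x).
\end{align*}
With $r=a+\Lambda_Q$ and $Bh=\int b_x\,h(dx)$, the perturbation solves
\begin{equation}\label{heq}
\partial_th=-rh+Bh+\mathcal C^+(h)-\Lambda_hh .
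\end{equation}
By \eqref{Bounds}, $Q$ has moments of all positive orders and $\pair{W_kK(\cdot,1)}{Q}<\infty$. By \eqref{Kbounds}, $\Lambda_Q$ is comparable to $K(\cdot,1)$.

\begin{lemma}\label{Lem:AC}
In the continuous case $Q$ is absolutely continuous.
\end{lemma}

\begin{proof}
The measure $rQ-\mathcal C^+(Q)$ is the gain term of fragmentation, which has a density. If $Q_s$ is the singular part of $Q$, then $\mathcal C^+(Q)-\mathcal C^+(Q_s)$ also has a density. Hence $rQ_s\le\mathcal C^+(Q_s)$. Integrating gives $\pair{\Lambda_Q}{Q_s}\le\frac12\pair{\Lambda_Q}{Q_s}$, so $Q_s=0$.
\end{proof}

The next lemma says that $B$ is regularizing, up to a part that the loss term can absorb.

\begin{lemma}\label{Lem:B}
For every $\e>0$ there is $C_\e$ such that
\begin{equation}\label{B1}
\|Bh\|_{\TV}\le\e\|h\|_{X_2}+C_\e\|h\|_H .
\end{equation}
If $\inf r>0$, there is $\theta<1$ such that for every $k\ge2$
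\begin{equation}\label{B2}
\|Bh\|_{X_k}\le\theta\pair{W_kr}{|h|}+C_k\|h\|_H .
\end{equation}
\end{lemma}

\begin{proof}
1. By Weierstrass' theorem in the variable $e^{-x}$, any $\chi\in C_c(0,\infty)$ is a uniform limit of linear combinations of the $e_q$. It is therefore also a uniform limit of functions $\int e_q\,\xi(q)\,dq$ with $\xi\in C_c(0,\infty)$. Thus for every $\e>0$,
\begin{equation}\label{Ehrling}
|\pair{\chi}{h}|\le\e\|h\|_{\TV}+C(\chi,\e)\|h\|_H .
\end{equation}

2. The map $x\mapsto b_x$ is continuous into $X_k$. In the continuous case this follows from Lemma \ref{Lem:AC}, the bound $K(x,y)\le\Omega(x)K(y,1)$, and continuity of translation in $L^1$.

Let $\|\cdot\|$ be the total variation norm or the norm of $X_k$. Suppose that $Z(x)\ge c>0$, and that $\|b_x\|\le\theta'Z(x)$ outside a compact interval $I\subset(0,\infty)$. Choose finitely many non-negative $\chi_j\in C_c(0,\infty)$ and points $x_j$ such that $\sum\chi_j\le1$, with equality on $I$, and $\|b_x-b_{x_j}\|\le\e$ on the support of $\chi_j$. Then
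\[
\Bigl\|b_x-\sum_j\chi_j(x)b_{x_j}\Bigr\|\le\theta'Z(x)+\e\qquad\text{for all }x.
\]
With \eqref{Ehrling}, this gives $\|Bh\|\le\theta\pair{Z}{|h|}+C\|h\|_H$ for any $\theta>\theta'$.

3. Since $\|b_x\|_{\TV}\le C\Omega(x)=o(W_2)$ at $0$ and $\infty$, we obtain \eqref{B1}. For \eqref{B2} we take $Z=W_kr$. As $x\to0$,
\[
\|b_x\|_{X_k}\le C\Omega(x)+Cx^{\gamma-1/2}=o(W_k(x)).
\]
For $x\ge1$ we have $|W_k(x+y)/W_k(x)-1|\le C(1+y)^k/x$. By \eqref{Kbounds} it follows that, as $x\to\infty$,
\[
\|b_x\|_{X_k}\le(1+o(1))\,W_k(x)\Bigl(\Lambda_Q(x)+\frac2{k+1}\,a(x)\Bigr).
\]
Under either hypothesis $\Lambda_Q\le C_0a$ for large $x$. So \eqref{B2} holds for any $\theta>(C_0+\frac23)/(C_0+1)$.
\end{proof}

We can now prove the main results.

\begin{proof}[Proof of Theorems \ref{Thm:Main} and \ref{Thm:Discrete}]
Existence and uniqueness of solutions and of equilibria follow from Theorem \ref{Thm:Bounds}, Corollary \ref{Cor:Equilibrium} and Proposition \ref{Prop:Sum}.

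1. We first prove \eqref{StrongConv}. By \eqref{Bounds} and \eqref{Ehrling}, $h_t\to0$ weakly, and it suffices to prove convergence in total variation. This is immediate in the discrete case.

In the continuous case we apply Lemma \ref{Lem:Kato} to the negative part in \eqref{heq}, with loss rate $r+\Lambda_h=a+\Lambda_f$ and source $Bh+\mathcal C^+(h)$. Since $h^+\le f$,
\[
\|(\mathcal C^+(h))^-\|_{\TV}\le\iint K\,h^+(dx)h^-(dy)\le\pair{\Lambda_f}{h^-}.
\]
The quadratic term is thus absorbed with no smallness assumption, and
\[
\|h_t^-\|_{\TV}+\int_s^t\pair{a}{h_\tau^-}\,d\tau\le\|h_s^-\|_{\TV}+\int_s^t\|Bh_\tau\|_{\TV}\,d\tau .
\]
Here $\|Bh_\tau\|_{\TV}\to0$ by \eqref{B1}. Since $h^-\le Q$, for any $\delta>0$ we have
\[
\pair{a}{h^-}\ge\delta^\gamma\bigl(\|h^-\|_{\TV}-Q((0,\delta))\bigr).
\]
Hence $\limsup\|h_t^-\|_{\TV}\le Q((0,\delta))$, and so $\|h_t^-\|_{\TV}\to0$. As $\pair{1}{h_t}\to0$, also $\|h_t^+\|_{\TV}\to0$.

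2. Now suppose that $K$ is coercive, or (H2) holds, or sizes are discrete. Then $\inf r>0$, and $\|h_t\|_H\le Ce^{-\lambda_0t}$ by Theorem \ref{Thm:Contraction} or Proposition \ref{Prop:Sum}. Using \eqref{Kbounds} and $W_k(x+y)\le2^k(W_k(x)+W_k(y))$, we estimate
\[
\|\mathcal C^+(h)-\Lambda_hh\|_{X_k}\le C\iint K(x,y)W_k(x)\,|h|(dx)|h|(dy)\le C\pair{\Omega}{|h|}\,\pair{W_kr}{|h|}.
\]
By step 1 and \eqref{Bounds}, $\pair{\Omega}{|h_t|}\to0$. Let $\theta_1=(1+\theta)/2$. By \eqref{B2} there is $t_0\ge1$ such that
\[
\|\partial_th+rh\|_{X_k}\le\theta_1\pair{W_kr}{|h|}+C\|h\|_H\qquad\text{for }t\ge t_0 .
\]
Put $\lambda_1=(1-\theta_1)\inf r$, so that $r-\lambda_1\ge\theta_1r$, and apply Lemma \ref{Lem:Kato} to $e^{\lambda_1t}h_t$. The time integral of $\pair{W_kr}{|h|}$ is finite by \eqref{Bounds} and can be absorbed. We obtain
\begin{equation}\label{Final}
e^{\lambda_1t}\|h_t\|_{X_k}\le e^{\lambda_1t_0}\|h_{t_0}\|_{X_k}+C\int_{t_0}^te^{(\lambda_1-\lambda_0)s}\,ds .
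\end{equation}
This proves \eqref{ExpConv} for any $\lambda<\min(\lambda_0,\lambda_1)$.

3. In the discrete case $r(i)\to\infty$. We may replace $r$ by $\tilde r=\max(r,n)$ and $Bh$ by $Bh+(\tilde r-r)h$. This changes $r$ and $b_x$ at only finitely many sites, so \eqref{B2} holds with the same $\theta$. For large $n$ we have $\lambda_1>\lambda_0$, and then \eqref{Final} gives \eqref{ExpConv} with $\lambda=\lambda_0$. Finally, we may take $\lambda_0=1/2$ under (H1) and $\lambda_0=1$ under (H2).
\end{proof}

\begin{remark}\label{Rem:Sharp}
Consider the continuous case with the kernel \eqref{Power}, where $0<\alpha\le\beta\le\kappa$. Then $a+\Lambda_{f_t}\le Cx^\alpha$ for $x\le1$, so $f_t(\{x\})\ge e^{-Cx^\alpha t}f_0(\{x\})$. As $Q$ has no atoms, the datum $f_0=\sum_{n\ge1}2^{-n}\delta_{2^{-n}}$ gives $\|f_t-Q\|_{\TV}\ge ct^{-1/\alpha}$ for $t\ge1$. Thus \eqref{ExpConv} fails.

In the discrete case with $K\equiv\e$ we have $M_0'=\varrho-M_0-\frac\e2M_0^2$. Hence $M_0$ relaxes at a rate at most $1+\e\varrho$, and no rate larger than $1$ is valid for all kernels.
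\end{remark}

\section{Uniform Bounds in $X_k$}\label{Sec:Bounds}

It remains to prove Theorem \ref{Thm:Bounds}. Let $J(f)=\pair{\omega}{f}$. We begin with some elementary facts about non-negative measures $f$ of mass $\varrho$. First,
\begin{equation}\label{Fact1}
\iint K(x,y)\,xy\,f(dx)f(dy)\le C(1+J+M_2).
\end{equation}
Under (H2) the left side is $2\varrho\pair{xg}{f}$. Under (H1) it is at most $C\pair{x[x]^\kappa}{f}^2\le C\varrho\pair{x[x]^{2\kappa}}{f}$, and $x[x]^{2\kappa}\le\omega(x)+x^2$ because $\kappa\le1/3$.

Next, at least half of the mass lies in $(0,L]$, where $L=\max(1,2M_2/\varrho)$, and there $x\le L^2\omega(x)$. Hence
\begin{equation}\label{Fact2}
J\ge c(1+M_2)^{-2}.
\end{equation}
If $\psi\ge0$ is non-increasing, then $\Delta\psi\le-\frac12(\psi(x)+\psi(y))$, so that by \eqref{Kbounds}
\begin{equation}\label{Fact3}
\frac12\iint K\,\Delta\psi\,f(dx)f(dy)\le-\frac J2\,\pair{\psi K(\cdot,1)}{f}.
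\end{equation}
Finally, in both the continuous and the discrete case,
\begin{equation}\label{Fact4}
A(x^{-1/2}\wedge n)\le4x^{\gamma-1/2},\qquad Ax^k\le C_kx-c_kx^{k+\gamma}\quad(k\ge2),
\end{equation}
and $A\psi\le0$ whenever $\psi$ is convex with $\psi(0)=0$.

\begin{proof}[Proof of Theorem \ref{Thm:Bounds}]
1. \emph{Existence.} Replace $K$ by $K\wedge n$ and $A$ by $\one_{x\le n}A$. The result is an ordinary differential equation in $X_2$ with bounded linear and quadratic terms, which preserves positivity and mass. By \eqref{Fact1}, \eqref{Fact4} and subadditivity of $x^{-1/2}$, its solution satisfies $\frac d{dt}\|f\|_{X_2}\le C(1+\|f\|_{X_2})$, uniformly in $n$. On bounded time intervals the approximate solutions are therefore tight and equi-Lipschitz in total variation. A subsequence converges weakly, locally uniformly in time. Since $\Omega=o(W_2)$, the limit satisfies \eqref{CF} for bounded continuous $\psi$, and hence for bounded measurable $\psi$.

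2. \emph{Creation of moments.} Let $f$ be any solution, and suppose $M_k(f_s)<\infty$ for some $k\ge2$. Let $\psi_n$ equal $x^k$ on $[0,n]$ and follow its tangent line beyond $n$. It differs from a linear function by a bounded one, so it may be used in \eqref{CF}. We have $A\psi_n\le0$, and for $y\le x$
\[
0\le K\Delta\psi_n\le C\,\Omega(x)\Omega(y)\,y\,(x\wedge n)^{k-1}\le C\,W_2(y)\bigl(1+\psi_n(x)\bigr).
\]
By Gronwall's inequality $M_k$ is locally bounded on $[s,\infty)$. Letting $n\to\infty$ and using Fatou's lemma and \eqref{Fact4}, we get the integrated form of
\begin{equation}\label{Mk}
M_k'\le C(1+\|f\|_{X_2})^2(1+M_k)-cM_{k+\gamma}.
\end{equation}
In particular $M_{k+\gamma}$ is finite at almost every later time. By induction, all positive moments are locally bounded, and thus locally Lipschitz, on $(0,\infty)$. For $k=2$, using \eqref{Fact1} and Jensen's inequality, we also obtain
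\begin{equation}\label{M2}
M_2'\le C_1(1+J)-c_1M_2^{1+\gamma},
\end{equation}
where $C_1,c_1$ depend only on the coefficients and on $\varrho$.

3. \emph{A lower bound on the coagulation rate.} Suppose $\int_s^{s+1}J\le1$. By \eqref{M2}, the function $Y(t)=M_2(t)-C_1\int_s^t(1+J)$ satisfies $Y'\le-c_1Y_+^{1+\gamma}$. Thus $M_2\le(c_1\gamma/2)^{-1/\gamma}+2C_1$ on $[s+\frac12,s+1]$. In view of \eqref{Fact2}, we conclude that $\int_s^{s+1}J\ge c$ for every $s\ge0$. Hence
\begin{equation}\label{Jlower}
\int_s^tJ\ge c\,(t-s-1)\qquad\text{for }0\le s\le t .
\end{equation}

4. \emph{The negative moment.} In the discrete case $M_{-1/2}\le\varrho$. In the continuous case fix $t$, and for $0\le s\le t$ use the test function
\[
\psi_s(x)=(x^{-1/2}\wedge n)\,\one_{x\le1}\exp\Bigl(-c_2x^\kappa\int_s^tJ\Bigr),
\]
where $2c_2x^\kappa\le K(x,1)$ on $(0,1]$. It is non-increasing in $x$, so by \eqref{Fact3} the coagulation term absorbs $\pair{\partial_s\psi_s}{f_s}$. Therefore
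\[
\pair{\psi_t}{f_t}\le M_{-1/2}(f_0)+\int_0^t\pair{A\psi_s}{f_s}\,ds .
\]
Choose $\zeta>1$ with $\kappa\zeta<\min(\gamma,\frac12)$. By \eqref{Jlower}, $\psi_s(x)\le C(1+t-s)^{-\zeta}x^{-1/2-\kappa\zeta}$. Thus, for every $\e>0$,
\[
A\psi_s(x)\le C(1+t-s)^{-\zeta}x^{\gamma-\kappa\zeta-1/2}\le(1+t-s)^{-\zeta}\bigl(\e x^{-1/2}+C_\e x\bigr).
\]
Taking $\e=(\zeta-1)/2$ and letting $n\to\infty$, we find
\[
M_{-1/2}(f_t)\le M_{-1/2}(f_0)+C+\frac12\sup_{s\le t}M_{-1/2}(f_s).
\]
So $M_{-1/2}$ is bounded on $[0,\infty)$.

5. \emph{Proof of \eqref{Bounds}.} Now $J\le M_0$ is bounded. Then $M_2$ is bounded by \eqref{M2}, and $J\ge c$ by \eqref{Fact2}. Since $M_{k+\gamma}\ge cM_k^{1+\gamma/(k-1)}$, inequality \eqref{Mk} bounds every $M_k$ on $[1,\infty)$. Testing with $x^{-1/2}\wedge n$ and using \eqref{Fact3} and \eqref{Fact4} shows that $\pair{x^{-1/2}K(x,1)}{f_t}$ is locally integrable in time. This proves \eqref{Bounds}.

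6. \emph{Uniqueness under} (H2). Let $h$ be the difference and $\bar f$ the mean of two solutions. Apply Lemma \ref{Lem:Kato} with weight $w=1+x$ and loss rate $a+\Lambda_{\bar f}$. Since $w(x+y)+w(y)-w(x)=1+2y$ and $Aw=a$, we get the integrated form of
\[
\frac d{dt}\pair{w}{|h|}\le\iint K(x,y)(1+2y)\,|h|(dx)\bar f(dy)+\pair{a}{|h|}\le C\pair{w}{|h|}.
\]
Gronwall's inequality gives uniqueness.

7. \emph{Equilibria under} (H2). We use the dynamical fixed point argument of \cite{EMR}. Here $J\le\varrho$, so by \eqref{M2} the condition $M_2\le L_1$ is preserved if $L_1$ is large. It implies $J\ge c$. Moreover $K(x,1)\ge g(1)$, and $x^{1/2}\le\e\one_{x\le1}+x/\e$ for $0<\e\le1$. For $\psi=x^{-1/2}\wedge n$, inequalities \eqref{Fact3} and \eqref{Fact4} then give $\frac d{dt}\pair{\psi}{f}\le C-c\pair{\psi}{f}$, uniformly in $n\ge1$. Hence for large $L_2$ the set
\[
\{f\ge0:\ M_1(f)=\varrho,\ M_2(f)\le L_1,\ M_{-1/2}(f)\le L_2\}
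\]
is non-empty and invariant. It is convex and weakly compact, and the flow is weakly continuous on it, by uniqueness and the compactness argument of step 1. By the Schauder-Tychonoff theorem, the fixed points of the time-$2^{-n}$ maps form a decreasing sequence of non-empty compact sets. Any point of their intersection is an equilibrium.
\end{proof}

\end{document}
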